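# Closed geodesics on surfaces of large genus start to fill at the critical intensity of Poisson line percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a closed geodesic uniformly among those of length at most $2\pi^2sg$ on a Weil–Petersson random hyperbolic surface of genus $g$. We prove that, as $g\to\infty$, the probability that it fills the surface tends to $\sqrt{1-s^{-2}}$ for $s>1$ and to $0$ for $s\le1$. This answers a question of Wu and Xue in sharp form. The threshold is the critical intensity of Poisson line percolation in the hyperbolic plane. At this threshold the complement of the geodesic has a phase transition of Erdős–Rényi type: there is a unique giant cell for $s<1$, and none for $s\ge1$. The results follow from a theorem about deterministic expander surfaces.

## 1 Introduction

This paper treats the complement of a long random closed geodesic as a percolation model in finite volume. Let $X$ be a closed oriented hyperbolic surface of genus $g$ and area $A=4\pi(g-1)$. Let $c_L$ be uniformly distributed among its primitive closed geodesics of length at most $L$. The components of $X\setminus c_L$ are the **cells**, and $c_L$ **fills** if every cell is a disc. We let $g\to\infty$ and say that $c_L$ has **intensity** $s$ if
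$$\frac{2L}{\pi A}\to s .$$
For finite $s$ this means $L\sim2\pi^2sg$.

The infinite-volume counterpart is the invariant Poisson line process $\xi_s$ in $\mathbb H^2$. We normalize it so that a segment of length $\ell$ is crossed by $s\ell$ lines on average. Its **zero cell** is the cell containing a fixed origin $o$. Let $\theta(s)$ be the probability that the zero cell is unbounded, and let $\psi(s)$ be the probability that $o$ lies in the convex hull of its ideal boundary. Then
$$\theta(s)>0\iff\psi(s)>0\iff s<1. \tag{1.1}$$
For $\theta$ this is due to Porret-Blanc [P]; see also [BJST]. Bühler, Gusakova and Recke [BGR, Theorem 1.1] proved that the critical zero cell is bounded in every dimension. Positivity of $\psi$ for $s<1$ follows from [BGR, Lemma 3.5], which produces uncrossed rays near each of four diagonal directions with positive probability.

Our main result is that this critical point decides when geodesics fill.

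**Theorem 1.1.** *Let $X$ be a Weil–Petersson random surface of genus $g$, and let $c_L$ have intensity $s\in(0,\infty]$. Then*
$$\lim_{g\to\infty}\mathbb P(c_L\text{ fills }X)=\begin{cases}0,& s\le1,\\ \sqrt{1-s^{-2}},& s>1.\end{cases}$$

Here the probability is over both $X$ and $c_L$. In particular, most closed geodesics on most surfaces fill as soon as $L/g\to\infty$, and no fixed multiple of $g$ suffices.

For the second result, write $|\cdot|$ for area and let $Y_1,Y_2$ be the two largest cells. Put $\chi^-=\sum_Y\max\{-\chi(Y),0\}$, where the sum runs over all cells.

**Theorem 1.2** (Phase transition). *In the same setting, for $s\in(0,\infty)$,*
$$\frac{|Y_1|}{A}\to\theta(s),\qquad\frac{|Y_2|}{A}\to0,\qquad\frac{\chi^-}{2g-2}\to\psi(s)\qquad\text{in probability.}$$

**Deterministic surfaces.** Let $\mathcal S$ be the set of unoriented simple closed geodesics of $X$. We consider the following conditions on a sequence of surfaces with $g\to\infty$.

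- **(A1)** The first positive Laplace eigenvalue and the systole are bounded away from $0$.
- **(A2)** For every $\sigma>1$, the sums $\sum_{\alpha\in\mathcal S}e^{-\sigma\ell(\alpha)}$ are bounded.
- **(A3)** For every $K$ and all large $g$, any two distinct lifts to $\mathbb H^2$ of geodesics in $\mathcal S$ of length at most $K$ are at distance greater than $K$.

**Theorem 1.3.** *Assume (A1) and (A2), and let $c_L$ have intensity $s$.*

*(i) If (A3) holds and $1<s\le\infty$, then*
$$\mathbb P(c_L\text{ fills }X)-\prod_{\alpha\in\mathcal S}\big(1-e^{-s\ell(\alpha)}\big)\to0 .$$

*(ii) If $0<s<\infty$, the three limits of Theorem 1.2 hold. In particular, $\mathbb P(c_L\text{ fills }X)\to0$ for $s<1$.*

If the systole tends to infinity, the filling probability therefore jumps from $0$ to $1$ at $s=1$. We do not study the critical window. For deterministic sequences, we also do not decide whether $c_L$ fills at $s=1$.

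**Historical remarks.** Wu and Xue [WX] showed that typical closed geodesics on a random surface stop being simple at length of order $\sqrt g$. They asked whether typical geodesics of length much larger than $g$ fill. Dozier and Sapir [DS] proved that length much larger than $g\log^2g$ suffices, and this is the best earlier bound we know of. In the other direction, the isoperimetric inequality forces a filling geodesic to be longer than $2\pi(g-1)$.

On a fixed surface, long geodesics converge after rescaling to a *Euclidean* Poisson line process [ALSW]. That model has no phase transition. For recent work on the hyperbolic model and the associated covering problem, see [BT, Z] and the survey [GKT].

Several ideas below are borrowed. Counting closed geodesics through mixing goes back to Margulis and is also the approach of [DS]. The sprinkling argument for the giant cell adapts [AKS, ABS]. The count in Section 4.1 is a Gauss–Bonnet version of the Burton–Keane argument, which [BGR] adapted to hyperplane processes.

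**Organization.** Section 2 collects facts on Poisson lines, the geodesic flow and random surfaces. Section 3 approximates $c_L$ by independent segments and proves the results on filling. Section 4 proves the phase transition.

## 2 Preliminaries

Conditions (A1) and (A2) are in force except in Lemma 2.4. Constants $C$ may depend on the bounds in these conditions and on parameters fixed earlier, but never on $g$. We abbreviate "with probability tending to one" by w.h.p.

### 2.1 Poisson lines

Given a locally finite family of lines and a point $x$, let $\Lambda_R(x)$ be the closed set of directions in which the segment of length $R$ from $x$ is not crossed. Let $\omega_R(x)$ be the length of the longest arc of directions complementary to $\Lambda_R(x)$. We set $\omega_R(x)=\infty$ if $\Lambda_R(x)$ is empty.

For $\xi_s$ and $x=o$, put $\Lambda=\bigcap_R\Lambda_R$ and $\omega=\lim_R\omega_R$. Then $\theta(s)=\mathbb P(\Lambda\ne\emptyset)$ and $\psi(s)=\mathbb P(\omega\le\pi)$. Boundaries of convex sets have zero area, so invariance and Fubini's theorem give $\mathbb P(\omega=\pi)=0$.

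**Lemma 2.1.** *Let $0<s<1$.*

*(i) Almost surely on $\{\Lambda\neq\emptyset\}$, the part of the zero cell in $B(o,\rho)$ has area growing exponentially in $\rho$.*

*(ii) The function $\theta$ is right-continuous at $s$.*

*Proof.* The lines remove arcs from the circle of directions. The positions $\zeta$ and lengths $l\in(0,\pi)$ of these arcs form a Poisson process of intensity $s\,d\zeta\,dl/(4\sin^2(l/2))$. By [FFS], the uncovered set is locally a piece of the closed range of a subordinator whose potential density is of order $t^{-s}$ near $0$. Hence $\Lambda$ has Hausdorff dimension $1-s$ almost surely when it is non-empty [Be, Chapters 5 and 7].

(i) It follows that $\Lambda$ contains exponentially many points at mutual angles at least $e^{-\rho}$. Suppose two consecutive ones form an angle $\phi\le\pi/2$. The cell then contains the sector between them of radius $h$, where $\cosh h=1/\sin(\phi/2)$. We have $h\le\rho+2$, and the sector has area $\phi(\cosh h-1)\ge2-\pi/2$.

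(ii) By Frostman's lemma, a non-empty $\Lambda$ carries a probability measure $\nu$ with finite energy for some positive exponent. Let $\Lambda'_R$ be defined from an independent process $\xi_t$. A triangle is hit on average by $t$ times half its perimeter many lines. Therefore $e^{tR}\nu(\Lambda_R')$ has conditional mean $1$ and conditional second moment at most
$$I_t=\iint\sin\big(\tfrac12\angle(\zeta,\zeta')\big)^{-t}\,d\nu\, d\nu .$$
So $\Lambda$ meets $\bigcap_R\Lambda'_R$ with conditional probability at least $1/I_t$. This tends to $1$ as $t\downarrow0$. ∎

### 2.2 The geodesic flow

Write $X=\Gamma\backslash\mathbb H^2$ and $G=\mathrm{PSL}_2(\mathbb R)$. The unit tangent bundle $M=\Gamma\backslash G$ carries the Liouville probability measure $m$ and the metric induced by a left-invariant metric on $G$. The geodesic flow is $v\mapsto va_t$, where $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$.

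A **random segment** is an orbit segment whose initial vector has law $m$. By Crofton's formula, a random segment of length $t$ crosses a fixed curve of length $\ell$, at an angle of at least $\phi$, on average
$$\frac{2t\ell\cos\phi}{\pi A}\quad\text{times.}\tag{2.1}$$

We use Ratner's mixing theorem [R], with the uniform constants of [Ma]. There are $C,\kappa>0$, depending only on the spectral gap, such that
$$\Big|\int f_1(va_t)f_2(v)\,dm-\int f_1\,dm\int f_2\,dm\Big|\le Ce^{-\kappa t}\|f_1\|_*\|f_2\|_* \qquad(t\ge0). \tag{2.2}$$
Here $\|f\|_*$ is the sum of the $L^2$-norms of $f$ and of its first three derivatives along the fibres of $M\to X$. For functions on $X$ it is the $L^2$-norm.

Call a compact set $U\subset X$ **$K$-isolated** if the components of its preimage in $\mathbb H^2$ are convex and at mutual distance greater than $K$. We apply this to geodesic arcs, closed geodesics, discs and finite unions of these. Distinct visits of a geodesic to such a set are more than time $K$ apart. Let $U^+$ be the $1$-neighbourhood of $U$.

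**Lemma 2.2.** *Let $U$ be $K$-isolated, where $K\ge4$. Let $t\ge1$ and put $\mu=t|U^+|/A$.*

*(i) The expected number of pairs of distinct visits to $U$ by a random segment of length $t$ is at most $C\mu(e^{-\kappa K}+\mu)$.*

*(ii) Consider the vectors at which $N$ independent random segments of length $t$ enter $U$. They form a point process within total variation distance $CN\mu(e^{-\kappa K}+\mu)$ of the Poisson process with the same intensity.*

*Proof.* Each visit gives a time interval of length $2$ spent in $U^+$, and these intervals are at least $K-2$ apart. So the number of pairs is at most the measure of the set of $(t_1,t_2)\in[-1,t+1]^2$ such that $|t_1-t_2|\ge K-2$ and the orbit is in $U^+$ at both times. Applying (2.2) to the indicator of $U^+$ gives (i).

If one segment enters $U$ exactly $J$ times, its entry process is within distance $C\big(\mathbb E\binom J2+(\mathbb EJ)^2\big)$ of a Poisson process. Since $\mathbb EJ\le C\mu$, summing over the segments gives (ii). ∎

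Put $s'=2Nt/(\pi A)$. For a disc, the Poisson process in (ii) describes the chords of $\xi_{s'}$. For a closed geodesic $\alpha$, its total intensity is $s'\ell(\alpha)$.

### 2.3 Short loops and random surfaces

Let $\alpha\in\mathcal S$ have deck transformation $\gamma$. Write $Z_r(\alpha)\subset\langle\gamma\rangle\backslash\mathbb H^2$ for the collar of points that $\gamma$ moves by at most $r$. Write $X_{\le r}$ for the set of points of injectivity radius at most $r$.

**Lemma 2.3.** *For $\sigma>1$ and $r\ge1$,*
$$\sum_{\alpha\in\mathcal S}|Z_r(\alpha)|\le C_\sigma re^{\sigma r}.$$
*The set $X_{\le r}$ is the union of the images of the collars $Z_{2r}(\alpha)$, and $|X_{\le r}|\le Ce^{3r}$.*

*Proof.* A point at distance $h$ from the axis is moved by the distance $d$ satisfying $\sinh(d/2)=\cosh h\,\sinh(\ell(\alpha)/2)$. Hence $Z_r(\alpha)$ is empty if $\ell(\alpha)>r$. Otherwise its area is at most $Cre^{(r-\ell(\alpha))/2}\le Cre^{\sigma(r-\ell(\alpha))}$, and we sum using (A2). The second assertion holds because a shortest essential loop through a point is simple. ∎

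**Lemma 2.4.** *For each $\delta>0$ there are sets $\mathcal G_g$ of surfaces, of Weil–Petersson probability at least $1-\delta$ for large $g$, such that every sequence $X_g\in\mathcal G_g$ satisfies (A1)–(A3).*

*Proof.* We use three known facts about Weil–Petersson random surfaces.

- The spectral gap exceeds a universal positive constant w.h.p. [Mi].
- The lengths of the simple closed geodesics converge in law to a Poisson process with intensity $(\cosh t-1)\,dt/t$ [MP].
- For each fixed $K$, the condition in (A3) holds w.h.p. [MT].

It remains to check (A2). The Weil–Petersson volumes satisfy $V_{h,k}(x)\le e^{\sum x_i/2}V_{h,k}$ and $V_{g-1,2}+\sum_iV_{i,1}V_{g-i,1}\le CV_g$ [Mi]. Mirzakhani's integration formula then gives
$$\mathbb E\sum_{\alpha\in\mathcal S}f(\ell(\alpha))\le C\int_0^\infty f(t)\,te^t\,dt\qquad(f\ge0).\tag{2.3}$$
Now apply Markov's inequality with $f(t)=e^{-(1+1/j)t}$ for every $j\ge1$. ∎

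In particular, Theorem 1.2 follows from Theorem 1.3(ii).

## 3 Chains and vacant arcs

Put
$$T=(\log g)^2,\qquad\tau=B\log g,\qquad\varepsilon=g^{-10},$$
where the constant $B$ is chosen in Section 3.2. Call $n$ **admissible** if $3\le n\le g^2$ and $n(T+\tau)\le L-T$.

**Definition 3.1** (Chain). A **chain** is a cyclic sequence $b_1,e_1,\dots,b_n,e_n$ of orbit segments in $M$, each starting within distance $\varepsilon$ of the end of its predecessor. The **blocks** $b_i$ have length $T$. The **connectors** $e_i$ have length $t_i$, where $t_i=\tau$ for $i<n$ and $t_n\ge\tau$. The total length is denoted by $u$.

By the shadowing lemma, a chain is $C\varepsilon$-close in $M$ to the closed geodesic $c$ in its free homotopy class, and $|\ell(c)-u|\le Cn\varepsilon$. The following proposition is the main tool of the paper.

**Proposition 3.2** (Decoupling). *Let $c_L$ have positive intensity and let $n$ be admissible. There is a random chain with $u\in[L-T,L]$ and the following properties.*

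*(a) The law of its closed geodesic $c$ is within total variation distance $o(1)$ of the law of $c_L$.*

*(b) The initial vectors $v_1,\dots,v_n$ of the blocks have joint density $1+o(1)$, uniformly, with respect to $m^n$.*

*(c) For each $i$, the path $b_ie_ib_{i+1}$ is $C\varepsilon$-close to an orbit segment with some initial vector $w_i$. Given $u$, the vectors $w_i$ and $(v_j)_{j\ne i,i+1}$ have joint density at most $2$ with respect to $m^{n-1}$.*

We prove it in Section 3.2. By (a), we may work with $c$ in place of $c_L$. When $s<\infty$ we take the largest admissible $n$, unless stated otherwise. Then
$$\frac{2nT}{\pi A}\to s,\qquad t_n\le3T,\qquad\sum_it_i\le CA\tau/T=o(A).\tag{3.1}$$

### 3.1 The filling threshold

**Lemma 3.3** (Local limit). *Let $s<\infty$. Let $U$ be the union of a bounded number of discs of fixed radius and closed geodesics of bounded length. Suppose that $U$ is $K_g$-isolated, where $K_g\to\infty$. Then the vectors at which $c$ enters $U$ can be coupled with the Poisson process of Lemma 2.2(ii), for $N=n$ and $t=T$. In this coupling the two sets are w.h.p. in bijection, with corresponding vectors at distance $o(1)$.*

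*Proof.* By (b) and Lemma 2.2(ii), the statement holds for the entries of the blocks. By (c) and (3.1), w.h.p. no connector meets $U^+$.

Consider the vectors within distance $1/g$ of a vector tangent to $\partial U$. In unit time they sweep out a set of measure $O(1/(gA))$, so w.h.p. no block contains one. On these events, all entries are transverse enough to persist under a perturbation of size $C\varepsilon$. Hence the entries of $c$ correspond to those of the blocks. ∎

Call a geodesic arc **vacant** if $c$ does not cross it transversally. Call it **$\phi$-blocked** if some block crosses it, at an angle of at least $\phi$, at distance at least $2$ from its ends.

**Lemma 3.4.** *Suppose that $2nT/(\pi A)\to s$ and $1<\sigma<s<\infty$. There are $\phi>0$ and $K$ such that, for large $g$, every $K$-isolated arc $W$ of length $\ell\le T$ satisfies*
$$\mathbb P(W\text{ is not }\phi\text{-blocked})\le Ce^{-\sigma\ell}.$$

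*Proof.* We may assume $\ell\ge5$, so that $|W^+|\le C\ell$. Let $J$ count the relevant crossings by one random segment of length $T$. By (2.1) and Lemma 2.2(i),
$$\mathbb P(J\ge1)\ge\mathbb EJ-\mathbb E\binom J2\ge\frac{2T}{\pi A}\Big((\ell-4)\cos\phi-C\ell e^{-\kappa K}-C\ell\frac{T^2}{A}\Big).$$
By (b), the probability in the lemma is at most $2\exp(-n\,\mathbb P(J\ge1))$. Take $\phi$ small and $K$ large. ∎

*Proof of Theorem 1.3(i).* A filling geodesic crosses every $\alpha\in\mathcal S$. By (A3) and Lemma 3.3, for all finite $s$ and $K$,
$$\mathbb P(c\text{ fills})\le\prod_{\ell(\alpha)\le K}\big(1-e^{-s\ell(\alpha)}\big)+o(1).\tag{3.2}$$
For $s>1$, condition (A2) makes $\sum_{\ell(\alpha)>K}e^{-s\ell(\alpha)}$ uniformly small when $K$ is large. This proves the upper bound.

For the lower bound we only assume that $n$ is admissible and $2nT/(\pi A)\to s\in(1,\infty)$. This also covers infinite intensity, because the product tends to $1$ uniformly as $s\to\infty$, by (A1) and (A2).

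If $c$ does not fill, some simple closed geodesic is vacant, so there are arbitrarily long vacant arcs. We show that this is unlikely once the short closed geodesics have been crossed.

*Step 1: Discretization.* Fix $1<\sigma'<\sigma<s$ and $\delta>0$. Take $\phi$ and $K$ from Lemma 3.4. Choose $\eta\in(0,1/4)$ much smaller than $\phi$ and the systole, and fix a maximal $\eta$-separated subset of $X$. A **net arc** is a geodesic arc with both endpoints in this set. At most $Ce^\ell$ net arcs of length at most $\ell$ start at a given point.

Moving the endpoints of a lift by at most $\eta$ approximates any arc $w$ by a net arc $W$. If $W$ is $\phi$-blocked, then $c$ crosses $w$. Call $w$ **separated** if its distinct lifts are at distance at least $K+1$. In that case $W$ is $K$-isolated.

*Step 2: Arcs that are not separated.* Let $K_1>K+1$ be large and put $\mathcal B=X_{\le K_1}$. Suppose that $w$ avoids $\mathcal B$ and is not separated. Take a shortest subarc $w'$ that has two distinct lifts at distance at most $K+1$.

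By minimality, $w'$ is separated. Moreover, a lift $[p,q]$ of $w'$ satisfies $d(q,\gamma p)=K+1$ for some $\gamma\ne1$. Since $d(p,\gamma p)>2K_1$, the length of $w'$ is at least $K_1$.

The loop formed by $w'$ and the projection of $[q,\gamma p]$ is simple. Indeed, $w'$ is embedded because it is separated, and $[q,\gamma p]$ embeds because it is shorter than the injectivity radius at $q$. If an interior point of $[q,\gamma p]$ lay on a lift of $w'$, that lift would be at distance less than $K+1$ from both $[p,q]$ and $\gamma[p,q]$. It would then equal both, which is impossible. So $\gamma$ represents some $\alpha\in\mathcal S$.

We now count the net arcs that approximate such arcs $w'$ of length in $[j,j+1)$. The initial net point lifts to $Z_{j+K+3}(\alpha)$. The disjoint $\eta/2$-balls around these lifts lie in $Z_{j+K+4}(\alpha)$. Given the initial point and $\gamma$, there are at most $C$ choices for the final point. By Lemma 2.3, the number of these net arcs is at most $Cje^{\sigma'j}$, where $C$ does not depend on $K_1$.

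*Step 3: A union bound.* Put $\ell_*=\frac{2}{\sigma-1}\log g$ and let $D$ be a large constant. We claim that the following hold with probability at least $1-\delta$.

1. Every vacant arc of length at most $\ell_*$ that avoids $\mathcal B$ is separated.
2. No separated vacant arc has length $\ell_*$.
3. No separated vacant arc of length $D$ starts within distance $1$ of $\mathcal B$.

By Lemma 3.4 and Steps 1 and 2, the three failure probabilities are at most
$$C\sum_{j\ge K_1-1}je^{-(\sigma-\sigma')j},\qquad CAe^{-(\sigma-1)\ell_*},\qquad C(K_1)e^{-(\sigma-1)D},$$
respectively. The last bound uses Lemma 2.3. The middle term tends to zero. Choosing first $K_1$ and then $D$ proves the claim.

*Step 4: The thin part.* By Lemma 2.3, (A1) and (A3), the set $\mathcal B$ consists of boundedly many collars of bounded width. Their lifts are convex, and the distances between these lifts tend to infinity. So, for large $g$, a geodesic that leaves $\mathcal B$ stays outside for time greater than $D+1$.

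Let $H$ be the event that each $\alpha\in\mathcal S$ with $\ell(\alpha)\le2K_1$ is crossed by a block at an angle of at least $\phi_1$. By (b), (2.1) and Lemma 2.2(ii), if $\phi_1$ is small and $g$ is large, then
$$\mathbb P(H)\ge\prod_{\alpha\in\mathcal S}\big(1-e^{-s\ell(\alpha)}\big)-\delta .$$
The middle part of a long arc inside a collar winds around the core and is exponentially close to it. Hence there is a constant $D_1$ such that, on $H$, no vacant arc of length $D_1$ lies in $\mathcal B$.

*Step 5: Conclusion.* Assume that $H$ and properties 1–3 hold, and that some arc of length $\ell_*+D_1+D+1$ is vacant. By properties 1 and 2, it meets $\mathcal B$ within time $\ell_*$. By Step 4, it leaves $\mathcal B$ within a further time $D_1$ and then stays outside for time $D+1$. This contradicts properties 1 and 3.

Thus $c$ fills with probability at least $\mathbb P(H)-\delta$. Since $\delta$ is arbitrary, the proof is complete. ∎

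*Proof of Theorem 1.1.* By the Poisson convergence of the length spectrum,
$$\mathbb E\prod_{\ell(\alpha)\le K}\big(1-e^{-s\ell(\alpha)}\big)\to\exp\Big(-\int_0^Ke^{-st}\,\frac{\cosh t-1}{t}\,dt\Big).$$
For $s\le1$ the integral diverges as $K\to\infty$, so (3.2) and Lemma 2.4 give the limit $0$.

For $1<s<\infty$, the bound (2.3) controls the factors with $\ell(\alpha)>K$. Frullani's formula gives
$$\int_0^\infty e^{-st}\,\frac{\cosh t-1}{t}\,dt=\frac12\log\frac{s^2}{s^2-1}.$$
Theorem 1.3(i) and Lemma 2.4 now give the limit $\sqrt{1-s^{-2}}$. For $s=\infty$ they give the limit $1$ directly. ∎

### 3.2 Proof of Proposition 3.2

We perturb the flow at the two ends of each connector and consider the closed paths of the resulting Markov chain. Mixing makes the blocks almost independent. The geometric side of the trace formula shows that all closed geodesics receive almost the same weight.

*The measure.* Let $\varphi$ be a smooth probability density on $G$, supported in the $\varepsilon$-ball around the identity, with derivatives up to order three bounded by $C\varepsilon^{-6}$. By (A1), this ball embeds in $M$ at every point.

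Let $k(v,\cdot)$ be the $m$-density of $vh$, where $h$ has density $\varphi$. The kernel $k$ integrates to one in each variable. The function
$$k_t(v,w)=\int k(v,z)\,k(za_t,w)\,dm(z)$$
is a correlation of two functions whose norms $\|\cdot\|_*$ are at most $g^C$. By (2.2), we can choose $B$ so that
$$|k_t(v,w)-1|\le g^{-10}\qquad\text{for all }t\ge\tau\text{ and all }v,w\in M.\tag{3.3}$$

Let $p$ be a probability density for the total length $u$. Let $z_i$ denote the initial vector of $e_i$, and put $v_{n+1}=v_1$. Define a measure on chains by
$$dQ=p(u)\,du\prod_{i=1}^nk(v_ia_T,z_i)\,k(z_ia_{t_i},v_{i+1})\,dm(v_i)\,dm(z_i).$$
Integrating out all the $z_i$ and using (3.3) shows that $Q$ has total mass $1+o(1)$. It also shows that (b) holds after normalization.

For (c), integrate out only the $z_j$ with $j\ne i$. What remains is at most $1+o(1)$ times the following law. The vectors $v_j$, $j\ne i+1$, are independent with law $m$. Further, $z_i=v_ia_Th$ and $v_{i+1}=z_ia_{t_i}h'$, where $h$ and $h'$ are independent with density $\varphi$. By shadowing in $G$, we can take $w_i=v_iq$, where $q\in G$ depends only on $h,h'$ and $u$. Since $m$ is right-invariant, (c) follows.

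*The weight of a closed geodesic.* Let $u$ have density $p$, and let all $h_i,h_i'$ be independent with density $\varphi$. Let $f$ be the density on $G$ of
$$\mathbf g=(a_Th_1a_{t_1}h_1')\cdots(a_Th_na_{t_n}h_n').$$
By shadowing, $\mathbf g$ is hyperbolic, and its translation length satisfies $|\ell(\mathbf g)-u|\le Cn\varepsilon$.

Consider the conjugacy class of $\gamma\in\Gamma$, with length $\ell$, primitive length $\ell_0$ and centralizer $\Gamma_\gamma$. Unfolding the integral that defines $Q$ shows that the chains in this class have mass
$$\int_{\Gamma_\gamma\backslash G}f(x^{-1}\gamma x)\,dx=\ell_0\int_{\{a_t\}\backslash G}f(x^{-1}a_\ell x)\,dx=\frac{C_0\,\ell_0\,p^*(\ell)}{\sinh^2(\ell/2)}.\tag{3.4}$$
The last equality is Weyl's integration formula. The constant $C_0>0$ is universal, and $p^*$ is the continuous density of $\ell(\mathbf g)$.

To compare $p^*$ with $p$, fix the $h_i$ and $h_i'$. Then $\mathbf g$ is conjugate to $a_{t_n}b$, where $b$ does not depend on $u$. Shadowing gives $b=qa_{t'}q'$, with $t'\ge T/2$ and with $q,q'$ within $C\varepsilon$ of the identity. In particular $|b_{22}|\le|b_{11}|$. From
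$$2\cosh\big(\ell(\mathbf g)/2\big)=\big|b_{11}e^{t_n/2}+b_{22}e^{-t_n/2}\big|$$
we obtain $\partial_u\ell(\mathbf g)=1+o(1)$. Hence $p^*(\ell)$ equals $1+o(1)$ times an average of values of $p$ at points within $Cn\varepsilon$ of $\ell$.

*Counting.* The last two paragraphs, and the estimate of the total mass, are also valid for $n=1$. Apply them with $p$ uniform on $[y-2\delta,y+2\delta]$, where $y\ge L/2$ and $1/g\le\delta\le1$. By (3.4), the number of primitive classes with length in $[y-\delta,y+\delta]$ is at most $C\delta e^y/y$.

Also, for every $y$, at most $Cge^y$ classes have length at most $y$. To see this, cover $X$ by $Cg$ unit discs and count orbit points using the systole bound.

These two estimates show that each of the following families has $o(e^L/L)$ members:

- the primitive classes of length at most $L-T+1$;
- the primitive classes of length within $1/g$ of $L$;
- the non-primitive classes of length at most $L+1$.

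Finally, take $p(u)=Z^{-1}\sinh^2(u/2)/u$ on $[L-T,L]$. The normalizing constant $Z$ is of order $e^L/L$. By (3.4), every class has mass at most $(1+o(1))C_0/Z$, and classes longer than $L+1/g$ have mass zero. Every primitive class with length in $[L-T+1,L-1/g]$ has mass $(1+o(1))C_0/Z$. Since the total mass is $1+o(1)$, property (a) follows. ∎

## 4 The phase transition

We now prove Theorem 1.3(ii). Fix $s\in(0,\infty)$, and define $\Lambda_R(x)$ and $\omega_R(x)$ using the lifts of $c$.

Take two independent uniform points of $X$. By Lemma 2.3, the discs of radius $R+1$ around them w.h.p. satisfy the hypothesis of Lemma 3.3. For Poisson lines, $\omega_R$ is almost surely a continuous function of the chords. Computing first and second moments therefore gives
$$\frac1A\int_XF(\omega_R(x))\,dx\to\mathbb EF(\omega_R)\quad\text{in probability}\tag{4.1}$$
for every continuous function $F$ on $[0,\infty]$.

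### 4.1 The topology of the cells

Each lift of a cell $Y$ is convex. If $\chi(Y)<0$, the convex core of $Y$ has area $-2\pi\chi(Y)$. An interior point of the core lies in the convex hull of the endpoints of its vacant rays. Hence
$$2\pi\chi^-\le\big|\{x:\omega_R(x)\le\pi\}\big|.\tag{4.2}$$

For the converse, we place marks on the boundary curves of the cells. Each curve of length at least $R$ receives marks at spacing at most $R$, which uses at most $4L/R$ marks in total. Each shorter curve receives one mark if its cell is not a disc. Such a curve is homotopic to a geodesic in $\mathcal S$ of length at most $R$ inside its cell, and each such geodesic accounts for at most two curves. By (A2), this adds $O_R(1)$ marks.

In a lift of $Y$, take the convex hull of the lifted marks, and let $Y'\subset\overline Y$ be its quotient. Its corners are marks, and its exterior angles are at most $\pi$. By the Gauss–Bonnet formula,
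$$|Y'|\le\pi\cdot\#\{\text{marks of }Y\}+2\pi\max\{-\chi(Y),0\}.$$

Suppose that $x\in Y$ satisfies $\omega_{3R}(x)\le\pi-\delta$. Then $Y$ is not a disc of perimeter less than $R$, so all its boundary curves are marked. Consider the lifted ray in a direction $\zeta\in\Lambda_{3R}(x)$.

- If it leaves the lifted cell, it does so at distance at least $3R$ from $x$ and within distance $R$ of a mark. The direction of that mark is within $Ce^{-2R}$ of $\zeta$.
- If it never leaves, then marks converge to its endpoint, because $\overline Y$ is compact.

When $R$ is large in terms of $\delta$, the directions of the marks therefore leave no gap of length $\pi$ or more. So $x\in Y'$, and
$$\big|\{x:\omega_{3R}(x)\le\pi-\delta\}\big|\le2\pi\chi^-+4\pi L/R+O_R(1).\tag{4.3}$$

Divide (4.2) and (4.3) by $A=2\pi(2g-2)$ and apply (4.1). Then let $R\to\infty$ and $\delta\to0$. Since $\mathbb P(\omega=\pi)=0$, we obtain $\chi^-/(2g-2)\to\psi(s)$ in probability.

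### 4.2 The giant cell

If $\Lambda_R(x)=\emptyset$, the cell of $x$ has area at most $Ce^R$. By (4.1), for every $\delta>0$, w.h.p.
$$|Y_1|+|Y_2|\le(\theta(s)+\delta)A.\tag{4.4}$$
By (1.1), this settles the case $s\ge1$, including the critical point. For $s<1$, in view of (4.4), it suffices to show that
$$\liminf\mathbb E|Y_1|/A\ge\theta(s).$$

Fix $\delta>0$. By Lemma 2.1(ii), choose $s<s_1<s_2<1$ with $\theta(s_2)\ge\theta(s)-\delta$. Call the $n$ blocks of the chain **real**. Add independent random segments of length $T$ to obtain $N$ blocks in total, where $2NT/(\pi A)\to s_1$. Add also $\lceil A/T^2\rceil$ independent uniform points, called **centres**.

Put $\rho=\sqrt{\log g}$. Call $x$ **regular** if the disc of radius $\rho+1$ around it is $\frac15\log g$-isolated. By Lemma 2.3, all points outside a set of area $o(A)$ are regular.

For regular $x$, let $\mathcal L_x$ be the set of complete chords of $B(x,\rho)$ that contain a piece of one of the $N$ blocks. Call $x$ **anchored** if some centre in $B(x,\rho-1)$ is not separated from $x$ by a chord of $\mathcal L_x$. The nearest such centre is the **anchor** $z(x)$.

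*Step 1: Many points are anchored.* Prolong each block backwards by $2\rho$. Then every chord of $\mathcal L_x$ begins at an entry vector of a prolonged block. For these blocks, the error in Lemma 2.2(ii) is at most
$$Ce^\rho\big(g^{-\kappa/5}+Te^\rho/A\big)=o(1).\tag{4.5}$$
So w.h.p., in a suitable coupling, $\mathcal L_x$ is contained in the set of chords of $\xi_{s_2}$.

By Lemma 2.1(i), with probability at least $\theta(s_2)-o(1)$ the cell of $x$ for $\mathcal L_x$ has area at least $T^3=\rho^{12}$ inside $B(x,\rho-1)$. In that case it contains a centre w.h.p. The anchored set thus has expected area at least $(\theta(s)-\delta-o(1))A$.

*Step 2: Most anchored points lie in the cell of their anchor.* Suppose that $c$ crosses $[x,z(x)]$, and consider the visit of $c$ to $B(x,\rho+1)$ during which this happens. There are three cases.

- *The visit shadows a piece of a block inside $B(x,\rho)$.* The corresponding chord of $\mathcal L_x$ is within $g^{-5}$ of $c$ and does not separate $x$ from $z(x)$. Hence $x$ or some centre lies within $g^{-5}$ of $c$. This neighbourhood of $c$ has area $O(g^{-4})$, so this case is negligible.
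- *Otherwise the crossing is shadowed by a connector $e_i$. Suppose that $b_i$ or $b_{i+1}$ meets $B(x,\rho)$.* Then the orbit segment in (c) visits $B(x,\rho+1)$ twice. By Lemma 2.2(i), the sum over $i$ of the probabilities of this event is bounded as in (4.5).
- *The crossing is shadowed by $e_i$, and neither $b_i$ nor $b_{i+1}$ meets $B(x,\rho)$.* Then $z(x)$ equals the anchor computed without these two blocks. By (c), the connector $e_i$ comes within distance $1/2$ of the segment from $x$ to that anchor with probability at most $C\rho t_i/A$. By (3.1), the sum over $i$ is at most $C\rho\tau/T=o(1)$.

Thus w.h.p. all anchored points outside a set of area $o(A)$ lie in the same cell of $X\setminus c$ as their anchor.

*Step 3: Sprinkling.* By (2.2), we can fix $r$ with the following property. Whenever $E,F\subset X$ have area at least $\delta A$, the orbit segments of length $r$ from $E$ to $F$ have $m$-measure at least $\delta^2/2$. Call the orbit segments of length $r$ **links**. By (2.1) and Markov's inequality, there is a constant $k$ such that the links crossing more than $k$ of the $N$ blocks have measure at most $\delta^2/4$.

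Colour the centres red and blue, and give each anchored point the colour of its anchor. Call the colouring **balanced** if each colour occupies area at least $\delta A$. We claim that there is $j_0>0$ such that, w.h.p., the following holds for every balanced colouring: the red-to-blue links that cross no real block have measure at least $j_0$.

The claim concerns only blocks and centres, so by (b) we may take the blocks to be independent. Condition on the centres and on the unordered set of $N$ blocks. These determine the anchors, and the real blocks form a uniformly random subset of size $n$. Fix $q\in(s/s_1,1)$. We can couple so that, w.h.p., this subset is contained in the set obtained by retaining each block independently with probability $q$.

For a fixed balanced colouring, let $J$ be the measure of the red-to-blue links that cross no retained block. Then
$$\mathbb EJ\ge(1-q)^k\delta^2/4=:2j_0 .$$
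By (2.1), changing the status of one block changes $J$ by at most $CT/A$. The bounded differences inequality gives
$$\mathbb P(J<j_0)\le\exp\Big(-\frac{A^2}{CNT^2}\Big)\le e^{-A/(CT)}.$$
There are at most $2^{A/T^2+1}$ colourings, so a union bound proves the claim.

*Step 4: Conclusion.* Suppose a link is crossed by $c$ but by no real block. Then either it comes within distance $r+2$ of a connector, or one of its endpoints is within $g^{-5}$ of $c$. By (3.1), such links have measure $o(1)$. The links with an endpoint in the exceptional set of Step 2 also have measure $o(1)$ w.h.p.

Hence, w.h.p., every balanced colouring has a red centre and a blue centre in the same cell. In other words, no colouring that is constant on cells is balanced.

It follows that the centres in a single cell anchor all of the anchored set except for area at most $3\delta A$. Otherwise the cells could be divided into two groups, each anchoring area at least $\delta A$. Steps 1 and 2 now give
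$$\mathbb E|Y_1|\ge(\theta(s)-4\delta-o(1))A .$$
Since $\delta$ is arbitrary, this completes the proof of Theorem 1.3(ii). ∎

## References

[ABS] N. Alon, I. Benjamini, A. Stacey. Percolation on finite graphs and isoperimetric inequalities. *Ann. Probab.* 32 (2004).

[AKS] M. Ajtai, J. Komlós, E. Szemerédi. Largest random component of a $k$-cube. *Combinatorica* 2 (1982).

[ALSW] J. Athreya, S. Lalley, J. Sapir, M. Wroten. Local geometry of random geodesics on negatively curved surfaces. *Ann. H. Lebesgue* 4 (2021).

[Be] J. Bertoin. *Subordinators: examples and applications.* Lecture Notes in Math. 1717, Springer, 1999.

[BGR] T. Bühler, A. Gusakova, K. Recke. Critical Poisson hyperplane percolation in hyperbolic space has no unbounded cells. arXiv preprint, 2025.

[BJST] I. Benjamini, J. Jonasson, O. Schramm, J. Tykesson. Visibility to infinity in the hyperbolic plane, despite obstacles. *ALEA* 6 (2009).

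[BT] T. Bühler, C. Thäle. The volume of hyperbolic Poisson zero cells: critical divergence and exact second moment. arXiv:2604.05760.

[DS] B. Dozier, J. Sapir. Counting geodesics on expander surfaces. arXiv preprint, 2023.

[FFS] P. Fitzsimmons, B. Fristedt, L. Shepp. The set of real numbers left uncovered by random covering intervals. *Z. Wahrsch. Verw. Gebiete* 70 (1985).

[GKT] A. Gusakova, Z. Kabluchko, C. Thäle. Poisson hyperplanes in constant curvature spaces. arXiv:2611.37145.

[Ma] C. Matheus. Some quantitative versions of Ratner's mixing estimates. *Bull. Braz. Math. Soc.* 44 (2013).

[Mi] M. Mirzakhani. Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus. *J. Differential Geom.* 94 (2013).

[MP] M. Mirzakhani, B. Petri. Lengths of closed geodesics on random surfaces of large genus. *Comment. Math. Helv.* 94 (2019).

[MT] L. Monk, J. Thomas. The tangle-free hypothesis on random hyperbolic surfaces. *Int. Math. Res. Not.* (2022).

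[P] S. Porret-Blanc. Sur le caractère borné de la cellule de Crofton des mosaïques de géodésiques dans le plan hyperbolique. *C. R. Acad. Sci. Paris, Ser. I* 344 (2007).

[R] M. Ratner. The rate of mixing for geodesic and horocycle flows. *Ergodic Theory Dynam. Systems* 7 (1987).

[WX] Y. Wu, Y. Xue. Prime geodesic theorem and closed geodesics for large genus. arXiv preprint, 2022.

[Z] Y. Zhou. The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori. arXiv:2609.02156.
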